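\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\overline B}
\newcommand{\g}{\mathbf g}
\newcommand{\fg}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\del}{\partial}
\newcommand{\x}{\times}
\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}

\begin{document}

\title{On Hyperbolic Handlebodies and Their Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57M50; Secondary 22E40, 32Q28, 32V05}

\begin{abstract}
Gromov, Lawson and Thurston showed that a disk bundle of any given Euler
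number is real hyperbolic once the genus of its base is large. We extend
this to all oriented four--dimensional $2$--handlebodies, and to complex
hyperbolic geometry. If the cores of the $2$--handles are replaced by
surfaces of large genus, keeping the attaching link and its framing, the
result carries both a real and a complex convex cocompact hyperbolic
structure. The complex one is Stein, and its first Chern class can be any
integral lift of $w_2$. We also prove:
\begin{enumerate}
\item[(a)] A plumbing of disk bundles is complex hyperbolic whenever its
genera exceed a fixed linear function of its valences and Euler numbers.
\item[(b)] A closed irreducible graph manifold has a finite cover with a
spherical CR structure if and only if it is neither Euclidean nor Sol.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Hyperbolic four--manifolds of infinite volume come in two kinds, real and
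complex. Their ideal boundaries are the main source of conformally flat and
of spherical CR three--manifolds. Two basic open problems are to decide which
four--manifolds carry such metrics, and which closed three--manifolds carry
such boundary structures. In this paper we solve the first problem for
$2$--handlebodies, up to raising the genus of the $2$--handles. We solve the
CR case of the second for graph manifolds, up to finite covers.

Let $\B$ be the closed four--ball and $B$ its interior. In the \emph{real
case}, $B$ is the Poincar\'e ball and $G=SO_0(4,1)$. In the \emph{complex
case}, $B$ is the unit ball of $\C^2$ and $G=PU(2,1)$. Let $\Gamma\subset G$
be a discrete torsion--free subgroup, with domain of discontinuity
$\Omega\subset\del\B$. If $(B\cup\Omega)/\Gamma$ is compact, we call it a
real or complex \emph{Kleinian manifold}. Compactness is equivalent to
$\Gamma$ being convex cocompact~\cite{Bo}.

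A \emph{spherical CR structure} on a three--manifold is an atlas with values
in $S^3$ and transition maps in $PU(2,1)$. The boundary of a complex Kleinian
manifold has one, and its complex tangencies form a contact structure.

By a \emph{graph manifold} we mean a closed, orientable, irreducible
three--manifold which is cut into Seifert pieces by a possibly empty family
of incompressible tori. It is \emph{geometric} if it carries one of
Thurston's geometries. In the real case one has the following two results.

\begin{thm}[\cite{GLT, Ka1, Ku}]\label{t:GLT}
For each integer $e$, the disk bundle of Euler number $e$ over a closed
oriented surface of sufficiently large genus is a real Kleinian manifold.
\end{thm}

\begin{thm}[\cite{Ka1}]\label{t:Kapovich}
Every non--geometric graph manifold has a finite cover with a uniformizable
conformally flat structure.
\end{thm}

The paper~\cite{GLT} also contains knotted variants of
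Theorem~\ref{t:GLT}. Real hyperbolic structures on plumbings of large genus
are constructed in~\cite{MRS}.

The complex case is less developed; see~\cite{Ka2} for a survey. One
difficulty is that the complex ball has no totally geodesic hypersurfaces
from which to build fundamental polyhedra. Complex hyperbolic disk bundles
were found in~\cite{GKL, AGG, BG}, and the trivial bundle in~\cite{AG}.
Spherical CR structures on circle bundles appear in~\cite{FG}, and on
certain closed hyperbolic three--manifolds in~\cite{Sc}. In the negative
direction, Goldman's analysis of torus bundles gives:

\begin{thm}[\cite{Go1}]\label{t:Goldman}
A closed Euclidean or Sol three--manifold has no spherical CR structure.
\end{thm}

\section{Hyperbolic structures on $2$--handlebodies}\label{s:results}

Write $\Sigma_{g,b}$ for the compact, connected, oriented surface of genus
$g$ with $b$ boundary circles. Let $W$ be a compact, connected, oriented
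four--manifold obtained from a $1$--handlebody $V$ by attaching $2$--handles
along a framed link $K_1\cup\dots\cup K_r\subset\del V$.

\begin{defi}\label{d:Wg}
For $\g=(g_1,\dots,g_r)$, let $W(\g)$ be the manifold obtained by attaching
$\Sigma_{g_i,1}\x D^2$ to $V$ along the framed knot $K_i$, in place of
$D^2\x D^2$, for $i=1,\dots,r$.
\end{defi}

Adding $g_i$ trivial tubes to the core of the $i$--th handle gives an
embedding $W(\g)\subset W$. By the exact sequences of the pairs $(W,V)$ and
$(W(\g),V)$, it induces isomorphisms on $H_2$ and $H^2$. We use it to
identify these groups, together with the intersection forms and the classes
$w_2$. All diffeomorphisms below preserve orientations.

\begin{thm}\label{t:main}
Let $W$ be as above and let $c\in H^2(W;\Z)$ reduce to $w_2(W)$. There is an
integer $g_0$ such that, whenever $g_1,\dots,g_r\geq g_0$:
\begin{enumerate}
\item[(a)] $W(\g)$ is diffeomorphic to a real Kleinian manifold.
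\item[(b)] $W(\g)$ is diffeomorphic to a complex Kleinian manifold whose
interior is Stein and has first Chern class $c$.
\end{enumerate}
\end{thm}

Every compact Stein surface is a $2$--handlebody, and its first Chern class
reduces to $w_2$. Part (b) says that, after raising the genus, these two
necessary conditions already give a Stein structure of constant holomorphic
curvature. This should be compared with the theorems of Eliashberg and
Gompf~\cite{El, Gom}, where Stein structures are obtained after lowering the
framings or after replacing the $2$--handles by Casson handles.

We do not determine the least $g_0$, and it remains open which individual
handlebodies are Kleinian. For plumbings, however, we get a linear bound.

\begin{thm}\label{t:plumbing}
There is a constant $C$ with the following property. Plumb oriented disk
bundles over closed oriented surfaces according to a finite connected graph,
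with arbitrary signs on the edges. Suppose that at each vertex $v$ the genus
$g_v$, the valence $b_v$ and the Euler number $e_v$ satisfy
\[
g_v\geq C(b_v+|e_v|+1).
\]
Then the plumbing is diffeomorphic to a complex Kleinian manifold.
\end{thm}

This uniformity yields the CR counterpart of Theorem~\ref{t:Kapovich}. The
strategy of passing to covers with pieces of large genus is taken
from~\cite{Ka1}.

\begin{thm}\label{t:graph}
Every graph manifold which is not Euclidean, Nil or Sol has a finite cover
which is the boundary of a complex Kleinian manifold. A graph manifold has a
finite cover with a spherical CR structure if and only if it is neither
Euclidean nor Sol.
\end{thm}

\begin{proof}[Proof, assuming Theorem~\ref{t:plumbing}]
The Heisenberg group acts simply transitively on $S^3\setminus\{\infty\}$ by
elements of $PU(2,1)$, so its compact quotients are spherical CR. Hence the
second statement follows from the first and Theorem~\ref{t:Goldman}.

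Spherical manifolds are covered by $\del\B$. A Seifert manifold with
hyperbolic base is finitely covered by a circle bundle over an oriented
surface of genus at least two. Pull it back by a $q$--fold cover of the base
and then take a $q$--fold cover of the fibers. The Euler number is unchanged
and the genus exceeds $q$, so Theorem~\ref{t:plumbing} applies for large $q$.

Now let $M$ be non--geometric. By~\cite[Lemma~2.1]{KL}, after passing to a
finite cover, each Seifert piece is a product $S\x S^1$ with $S$ orientable
of genus at least two. For each decomposing torus $T$, the two adjacent
fibers generate a subgroup $\Lambda_T\subset H_1(T;\Z)$ of finite index
$k_T$. View $T$ as a boundary component of $S\x S^1$, with fiber $f$ and
horizontal circle $s$. The other fiber is $\pm(k_Ts+a_Tf)$ for some
$a_T\in\Z$, and $\Lambda_T=\langle f,k_Ts\rangle$. Let $a$ bound all the
$|a_T|$, and let $k$ bound the number of boundary circles of every $S$.

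Fix $q\geq 1$. Cap off the boundary circles of $S$ with cone points of orders
$qk_T$. The resulting hyperbolic orbifold is finitely covered by a surface.
So there is a connected cover $S'\to S$, say of degree $d$, which has degree
$qk_T$ on every circle over $s$. Its product with the $q$--fold cover of
$S^1$ induces on each torus over $T$ the cover given by $q\Lambda_T$. This
subgroup is the same from both sides of $T$. Taking enough copies of each
cover to make the total degrees equal, we can glue them to a finite cover of
$M$. Let $M'$ be a component of it.

On each torus of $M'$ the two fibers form a basis. A collar of the torus is
therefore the exterior of a Hopf link whose meridians are these fibers, and
$M'$ bounds a plumbing with one vertex for each piece $S'\x S^1$. In the
basis $s'=qk_Ts$, $f'=qf$, the other fiber is $\pm(s'+a_Tf')$. Hence
$|e_v|\leq ab_v$. Moreover $1\leq b_v\leq kd/q$, while $g_v>d$ by the
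Riemann--Hurwitz formula. Theorem~\ref{t:plumbing} applies as soon as
$q\geq C(a+2)k$.
\end{proof}

\section{Examples}\label{s:examples}

We spell out Theorem~\ref{t:main} for three choices of $W$.

\medskip
\noindent\textbf{First Example.} Attach one $2$--handle to the ball along an
unknot with framing $e$. Then $W(g)$ is the disk bundle of Euler number $e$
over the closed surface of genus $g$, and part (a) is Theorem~\ref{t:GLT}.
For $e=0$, part (b) gives another proof that some trivial bundle is complex
hyperbolic~\cite{AG}. The adjunction inequality for Stein
surfaces~\cite{LM} forces $e+|c|\leq 2g-2$. So $g_0$ must depend on both $W$
and $c$.

\medskip
\noindent\textbf{Second Example.} Attach $2$--handles to the ball along an
arbitrary framed link. Every symmetric integer matrix is a linking matrix.
Hence \emph{every integral symmetric bilinear form is the intersection form
of a manifold which is both real and complex Kleinian}.

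Every closed oriented three--manifold $M$ is the boundary of such a $W$. The
manifold $\del W(\g)$ is obtained from $M$ by replacing solid tori
$D^2\x S^1$ with copies of $\Sigma_{g_i,1}\x S^1$. It maps to $M$ with degree
one, and its first homology is $H_1(M;\Z)\oplus\Z^{2\sum g_i}$. It carries
both a conformally flat and a spherical CR uniformization.

\medskip
\noindent\textbf{Third Example.} Let $w_1,\dots,w_r$ be arbitrary words in
$x_1,\dots,x_k$, and represent them by a link in the boundary of a
$1$--handlebody. Computing $\pi_1(W(\g))$, we find that for all large $g$
the group
\[
\Bigl\langle\, x_1,\dots,x_k,\ a_{ij},\ b_{ij}\ \Bigm|\
w_i=\prod_{j=1}^{g}[a_{ij},b_{ij}],\quad i=1,\dots,r\,\Bigr\rangle
\]
is isomorphic to convex cocompact subgroups of both $SO_0(4,1)$ and
$PU(2,1)$.

\section{The proofs of Theorems~\ref{t:main} and~\ref{t:plumbing}}
\label{s:proof}

The new handle will be the normal disk bundle of a cusped Fuchsian surface.
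We cut off the cusp and bend the structure slightly, so that the long
boundary horocycle follows the attaching knot. Deforming a cusp in order to
close it up is the idea of Thurston's Dehn filling~\cite{Th}; see~\cite{Sc}
for a complex hyperbolic version. The deformations we use are akin to
bending~\cite{JM}. Knots were followed by chains of spheres in~\cite{GLT},
and Legendrian knots in~\cite{DG}. Our argument uses no fundamental
polyhedra. We treat both geometries at once until Proposition~\ref{p:handle}.

\medskip
\noindent\textbf{Structures and handles.} A \emph{$G$--structure} on a
four--manifold with boundary is an atlas of charts onto open subsets of
$\B$, with transition maps locally in $G$. The next lemma is standard.

\begin{lem}\label{l:complete}
A compact connected manifold $M$ with a $G$--structure is Kleinian.
\end{lem}

\begin{proof}
Suppose that interior points $p_i$ converge to a boundary point. For large
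$i$, the closed hyperbolic unit ball about $p_i$ is a compact subset of the
interior of one chart. So $(p_i)$ is not a Cauchy sequence, and the interior
of $M$ is complete.

The developing map $\widetilde M\to\B$ thus restricts to an isometry from
the interior onto $B$. An open map which is injective on a dense open subset
of a Hausdorff space is injective. Hence $M=(B\cup\Omega')/\Gamma$, with
$\Gamma$ acting freely and properly on $B\cup\Omega'$. In particular
$\Omega'\subset\Omega$. Now $M$ is compact and dense in the Hausdorff space
$(B\cup\Omega)/\Gamma$, so the two coincide.
\end{proof}

From now on $V$ is any compact manifold with a $G$--structure, possibly
disconnected. A link in $\del V$ is \emph{admissible} if it is oriented and
framed and if, in the complex case, it is Legendrian with the contact
framing.

Let $K$ be such a link, with $b$ components. Take the oriented disk bundle
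over $\Sigma_{g,b}$ which is trivialized over the boundary and has relative
Euler number $e$. Let $V(K,g,e)$ be the result of attaching it to $V$ along
the framed link $K$. If $K$ bounds a surface in $V$ with self--intersection
$t$ relative to the framing, the resulting closed surface has
self--intersection $t+e$. A change of framing amounts to a change of $e$
which is independent of $g$.

\medskip
\noindent\textbf{The model.} Let $P\subset B$ be a totally geodesic plane,
totally real in the complex case. It is preserved by
$PSL_2(\R)=SO_0(2,1)\subset G$. Orthogonal projection extends to an
equivariant bundle of closed disks
\[
\pi\co E=\B\setminus\del P\longrightarrow P.
\]
In the real case this bundle is equivariantly trivial. In the complex case
we may take $P=B\cap\R^2$. The fiber over the origin is then $\B\cap i\R^2$,
so $E$ is the unit disk bundle of $iTP$; see~\cite{Go3}.

Identify $P$ with the upper half--plane, with coordinate $\zeta=X+iY$, and
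regard $X$ and $Y$ as functions on $E$. Let $T_s,\delta_\lambda\in G$ be the
maps $\zeta\mapsto\zeta+s$ and $\zeta\mapsto\lambda\zeta$. Let $\tau\in\fg$
generate $T_s$, where $\fg$ is the Lie algebra of $G$.

There are coordinates $\B\setminus\{\infty\}=\R\x Q$ in which $T_s$
translates the first coordinate $x$. In the real case,
\[
Q=\{(y,v)\in\R^2\x\R\mid v\geq 0\},\qquad
\delta_\lambda(x,y,v)=(\lambda x,\lambda y,\lambda v),
\]
and $P=\{y=0,\ v>0\}$. In the complex case, start from the Siegel domain
$\{\operatorname{Re}u\geq|z|^2\}$ and put $z=x+iy$, $w=u-z^2$. Then
\[
Q=\{(y,w)\in\R\x\C\mid \operatorname{Re}w\geq 2y^2\},\qquad
\delta_\lambda(x,y,w)=(\lambda x,\lambda y,\lambda^2w),
\]
and $P=\{y=0,\ w>0\}$.

In both cases $\R\x\{0\}$ is $\del P\setminus\{\infty\}$, and in the complex
case it is Legendrian. The function $Y$ does not depend on $x$, and it has
degree one under $\delta_\lambda$. Setting $Y(0)=0$, we obtain half--balls
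$Q(\rho)=\{Y\leq\rho\}\subset Q$, which shrink to $0$ with $\rho$. Let $o$
denote the point $(0,0)\in\R\x Q$.

\medskip
\noindent\textbf{Half--tubes along a knot.} Let $K\subset\del V$ be an
admissible knot, parametrized by $\R/\Z$, and let $U$ be a neighborhood of
it in $V$. Lift $K$ to a curve $\widetilde K\co\R\to\del\B$ with
$\widetilde K(x+1)=\sigma\widetilde K(x)$, where $\sigma\in G$ is the
holonomy of $K$. Choose a smooth map $a\co\R\to G$ such that
\[
a(x+1)=\sigma a(x),\qquad a(x)o=\widetilde K(x),\qquad
a(x)_*\del_x=\widetilde K'(x).
\]
In the real case, require also that $a(x)_*\del_{y_1}$ give the framing.

Such a map exists. Indeed, $G$ acts transitively on the nonzero contact
vectors in the complex case. In the real case it acts transitively on the
nonzero tangent vectors equipped with a normal direction. In both cases the
stabilizer is the unipotent radical of the stabilizer of $o$, which is
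connected. So we are choosing a section of a bundle over the circle with
connected fibers. For $n\geq1$, put
\[
a_n(x)=a(x/n)\,\delta_n^{-1},\qquad
\Psi_n(p)=a_n(x)T_{-x}\,p,\quad\text{where }x=x(p).
\]

\begin{lem}\label{l:tube}
\begin{enumerate}
\item[(a)] For large $n$, $\Psi_n$ induces an embedding of
$\R/n\Z\x Q(3)$ onto a neighborhood of $K$ in $U$. The circles
$\R/n\Z\x\{q\}$ with $q\in\del Q\setminus\{0\}$ define the framing of $K$.
\item[(b)] As $n\to\infty$, the maps $s\mapsto a_n(x)^{-1}a_n(x+s)$ converge
to $s\mapsto T_s$ in $C^1$ on bounded intervals, uniformly in $x$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $\Psi_1$ preserves boundary and interior. It sends $(x,0)$ to
$\widetilde K(x)$, and its differential there is that of $a(x)T_{-x}$. So it
embeds $\R/\Z\x Q(\varepsilon)$ for small $\varepsilon$, with the stated
framing. For the complex case, note that $\del_y$ lies in the contact plane
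at $o$. Since $\Psi_n=\Psi_1\circ\delta_n^{-1}$, part (a) follows.

Let $\mathfrak p$ be the Lie algebra of the stabilizer of $o$. The map
$\kappa=a^{-1}a'-\tau$ is periodic and takes values in $\mathfrak p$. We have
$\Ad(\delta_n)\tau=n\tau$, whereas $\Ad(\delta_n)$ is diagonal on
$\mathfrak p$ with eigenvalues among $1$, $n^{-1}$ and $n^{-2}$. Hence
\[
a_n^{-1}a_n'(x)=\tau+n^{-1}\Ad(\delta_n)\,\kappa(x/n)=\tau+O(1/n),
\]
which gives (b).
\end{proof}

Let $V_0$ be $V$ with the half--tube $\Psi_n(\{Y<5/2\})$ removed. Up to
rounding corners, $V_0$ is diffeomorphic to $V$, and its new face corresponds
to a framed tubular neighborhood of $K$. Our $G$--structures on $V(K,g,e)$
will extend the given one on $V_0$, where one half--tube is removed for each
component of $K$.

In the complex case, the tangent vector of $K$ and an inward pointing vector
trivialize $\det TV$ along $K$. Since $V_0$ is a deformation retract of $V$,
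this determines, up to homotopy, a trivialization along the boundary of the
core surface of the handle. We call the corresponding relative first Chern
number of the core the \emph{Chern number of the handle}.

\medskip
\noindent\textbf{The local deformation.} Consider the following elements of
$PSL_2(\Z)$:
\[
\alpha(\zeta)=5-\frac1{\zeta-1},\qquad \beta(\zeta)=6-\frac1{\zeta-2}.
\]
They are hyperbolic, with fixed points $3\pm\sqrt3$ and $4\pm\sqrt3$. Their
axes cross at an angle whose cosine is $5/6$. Define $f\co\fg\x\fg\to G$ by
\[
f(\xi,\eta)=\exp(\xi)\exp(\eta)\exp(-\Ad_\alpha\xi)\exp(-\Ad_\beta\eta).
\]

\begin{lem}\label{l:open}
The image under $f$ of any neighborhood of $0$ contains a neighborhood of
the identity.
\end{lem}

\begin{proof}
We begin as in Goldman's computation for commutator maps~\cite{Go2}. We have
\[
df_0(\xi,\eta)=(1-\Ad_\alpha)\xi+(1-\Ad_\beta)\eta.
\]
The Killing--orthogonal complement of the image is the space fixed by
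$\Ad_\alpha$ and $\Ad_\beta$. The group $\langle\alpha,\beta\rangle$ is
non--elementary, hence Zariski dense in $PSL_2(\R)$, so this space is the
centralizer of $\so(2,1)$. In the complex case it is zero, and $f$ is a
submersion at $0$.

In the real case,
\[
\fg=\mathfrak m\oplus\so(2),\qquad
\mathfrak m=\so(2,1)\oplus(\R^{2,1}\otimes\R^2),
\]
and $df_0$ has image $\mathfrak m$. Write
$\log f=(m,\theta)\in\mathfrak m\oplus\so(2)$. Since $m$ is a submersion at
$0$, we can complete it to local coordinates $(m,k)$ on $\fg\x\fg$.

Let $u,v\in\R^{2,1}$ be the unit normals to the axes of $\alpha$ and $\beta$,
and let $e_1,e_2$ be an orthonormal basis of $\R^2$. Then $\Ad_\alpha$ fixes
$\xi=u\otimes e_1$ and $\Ad_\beta$ fixes $\eta=v\otimes e_2$. Thus
$f(s\xi,\pm s\eta)$ is a group commutator, and
\[
\log f(s\xi,\pm s\eta)=\pm s^2[\xi,\eta]+O(s^3).
\]
Up to sign, $[\xi,\eta]$ equals $\langle u,v\rangle\,e_1\wedge e_2$, which is
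a nonzero element of $\so(2)$.

Let $k_\pm$ be the $k$--coordinates of the points $(s\xi,\pm s\eta)$. Their
$m$--coordinates are $O(s^3)$, so $\theta(0,k_+)$ and $\theta(0,k_-)$ have
opposite signs for small $s>0$. Fix such an $s$. For all sufficiently small
$(m_0,\theta_0)$, the value $\theta_0$ lies between $\theta(m_0,k_+)$ and
$\theta(m_0,k_-)$. It is therefore attained on the segment joining these two
points. As $s$ can be arbitrarily small, the lemma follows.
\end{proof}

Next we need surfaces in which a copy of $(\alpha,\beta)$ occurs at bounded
intervals along each cusp.

\begin{lem}\label{l:surface}
Let $b\geq1$ and $N_1,\dots,N_b\geq2$. There is a torsion--free subgroup
$\Delta\subset PSL_2(\Z)$ of finite index such that $P/\Delta$ has genus
$1+\sum N_j$ and $b$ cusps, with the following property. Conjugate $\Delta$
in $PSL_2(\Z)$ so that the $j$--th cusp is at $\infty$, and let $n$ be its
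width. Then there are integers $m_i$, $i\in\Z$, such that
\[
m_{i+N_j}=m_i+n,\qquad 8\leq m_{i+1}-m_i\leq40,
\]
and $\Delta$ contains $T_{m_i}\alpha T_{-m_i}$ and $T_{m_i}\beta T_{-m_i}$.
\end{lem}

\begin{proof}
Given a finite connected trivalent ribbon graph, take one ideal triangle for
each vertex and glue them with zero shear along the edges. The result is
$P/\Delta$ for a torsion--free $\Delta\subset PSL_2(\Z)$, triangulated by the
image of the Farey tessellation. Its cusps correspond to the faces of the
graph. For a cusp at $\infty$, the lines $X=k$, $k\in\Z$, correspond in order
to the edges traversed by the boundary of that face. Suppose that steps $k$
and $l$ traverse the two sides of one edge. Then $\Delta$ contains the unique
element of $PSL_2(\Z)$ which takes the line $X=k$ to the line $X=l$ and
reverses its direction, namely $\zeta\mapsto l-1/(\zeta-k)$.

The theta graph in the torus has one face, with boundary word
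$AB^{-1}CA^{-1}BC^{-1}$. Subdivide $A=A_1A_2$ and attach a half--edge at the
new vertex. Call the result a \emph{bud}. The boundary enters along the
half--edge, reads
\[
A_2\,B^{-1}\,C\,A_2^{-1}\,A_1^{-1}\,B\,C^{-1}\,A_1,
\]
and leaves. Number these steps $m,\dots,m+7$. Then $m+1$ is paired with
$m+5$, and $m+2$ with $m+6$. The same holds if the word is read backwards.
These pairings are $T_m\alpha T_{-m}$ and $T_m\beta T_{-m}$.

Start with a tiling of the torus by $b$ hexagons. For each $j$, take the tree
dual to the zigzag triangulation of a polygon with $N_j+1$ sides. It has
$N_j+1$ leaves, and consecutive leaves are at distance at most $4$. Attach
one leaf to a new vertex on an edge of the $j$--th hexagon, on the side of
that hexagon. Put buds at the other leaves. The resulting ribbon graph has
$b$ faces and genus $1+\sum N_j$. Each hexagon edge is subdivided at most
twice, so there are at most $4+18+4$ steps between consecutive buds. Let the
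$m_i$ be the first steps of the buds.
\end{proof}

\medskip
\noindent\textbf{Attaching a handle.}

\begin{prop}\label{p:handle}
To each admissible knot $K\subset\del V$ with a neighborhood $U$ one can
assign an integer $N(K)\geq2$, depending only on the pair $(U,K)$ with its
$G$--structure, so that the following holds. Let $K=K_1\cup\dots\cup K_b$ be
an admissible link, with disjoint neighborhoods $U_j$, and let
$g>\sum N(K_j)$. Put
\[
e=0\ \text{ in the real case},\qquad e=2g-2+b\ \text{ in the complex case}.
\]
Then $V(K,g,e)$ has a $G$--structure which agrees with the given one outside
the $U_j$. In the complex case the handle has Chern number zero.
\end{prop}

\begin{proof}
Write $g=1+\sum N_j$ with $N_j\geq N(K_j)$, and take $\Delta$ from
Lemma~\ref{l:surface}. The $j$--th cusp has width $n\geq N_j$. Each
requirement below will be that this $n$ exceed a bound depending only on
$(U_j,K_j)$. These bounds define $N(K_j)$.

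Remove from $P$ all $PSL_2(\Z)$--translates of the horoball $\{Y>3\}$, and
let $E_0\subset E$ be the preimage of what is left.

\smallskip
\emph{Step 1: structures from flat connections.} Fix a
$PSL_2(\R)$--invariant Riemannian metric on the manifold with boundary $E$,
equal to the hyperbolic metric at the points of $P$. Regard elements of $\fg$
as vector fields on $\B$. A $\fg$--valued one--form $A$ then defines an
endomorphism $\hat A\co v\mapsto A(v)_p$ of each $T_pE$. Let $|A|$ be the
supremum of the operator norms of these endomorphisms. Suppose that $A$ is
defined on $E_0$ and satisfies
\begin{equation}\label{e:A}
dA+A\wedge A=0,\qquad \gamma^*A=\Ad_\gamma A\quad(\gamma\in\Delta),\qquad
|A|\leq\tfrac12 .
\end{equation}

Locally $A=\Phi^{-1}d\Phi$, for a $G$--valued map $\Phi$ which is unique up
to left multiplication by a constant. The map $D(p)=\Phi(p)p$ preserves
boundary and interior. Its differential is $\Phi(p)_*\circ(1+\hat A)$, so it
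is a local diffeomorphism to $\B$. For $\gamma\in\Delta$, the map
$p\mapsto\Phi(\gamma p)\gamma$ is another primitive of $A$, so $D\circ\gamma$
has the same form as $D$. Hence these maps define a $G$--structure on
$E_0/\Delta$, away from the faces over the horocycles.

\smallskip
\emph{Step 2: a family of flat connections.} Fix a smooth function $\phi$ on
$\R$ with $\phi(s)=1$ for $s\geq1/10$ and $\phi(-s)=1-\phi(s)$. For an
oriented Farey edge $\ell$, let $\phi_\ell(p)$ be the value of $\phi$ at the
signed distance from $\ell$ to $\pi(p)$. The distance is measured in the
metric $|d\zeta|/Y$, and is positive to the right of $\ell$.

On $E_0$ the forms $d\phi_\ell$ have compact supports, and the supports
belonging to different unoriented edges are disjoint. It suffices to check
this over $\{|X|\leq1/2,\ |\zeta|\geq1,\ Y\leq3\}$. There every edge other
than $X=0$ is at distance at least $\operatorname{arcsinh}(1/6)>1/10$.

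Choose $\xi_\ell\in\fg$ with $\xi_{-\ell}=-\xi_\ell$ and
$\xi_{\gamma\ell}=\Ad_\gamma\xi_\ell$ for $\gamma\in\Delta$. The sum
$A_0=\sum\xi_\ell\,d\phi_\ell$ over unoriented edges satisfies the first two
conditions in~\eqref{e:A}. Since $\Delta$ acts freely on the unoriented
edges, we may prescribe $\xi_\ell$ arbitrarily on one edge from each orbit.

\smallskip
\emph{Step 3: following the knot.} Move the $j$--th cusp to $\infty$. Let $n$
and $m_i$ be as in Lemma~\ref{l:surface}, and let $a_n$ and $\sigma$ be
associated with $K_j$. By Lemmas~\ref{l:tube}(b) and~\ref{l:open}, for large
$n$ we can solve
\begin{equation}\label{e:solve}
f(\xi_i,\eta_i)=a_n(m_i)^{-1}a_n(m_{i+1})\,T_{m_i-m_{i+1}}
\end{equation}
with $\xi_i,\eta_i\to0$ uniformly as $n\to\infty$. The right--hand side is
$N_j$--periodic in $i$, and we choose the solutions periodic as well.

To the upward lines $X=m_i+1$ and $X=m_i+2$ assign $\Ad(T_{m_i})\xi_i$ and
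$\Ad(T_{m_i})\eta_i$. Equivariance then assigns
\[
-\Ad(T_{m_i}\alpha)\xi_i\qquad\text{and}\qquad-\Ad(T_{m_i}\beta)\eta_i
\]
to the upward lines $X=m_i+5$ and $X=m_i+6$. Each edge of $P/\Delta$ used
here has both its ends at the $j$--th cusp, so different cusps do not
interfere. Do this at every cusp, and assign zero to all remaining edges.

The metric is invariant and $d\phi_\ell$ has compact support. So the terms of
$A_0$ coming from the $j$--th cusp have norm $O(\max_i(|\xi_i|+|\eta_i|))$,
with an absolute implied constant. This is at most $1/2$ for large $n$.

Let $E'=\{1\leq Y\leq3\}\subset E_0$. Only vertical edges contribute to $A_0$
on $E'$. Let $\Phi\co E'\to G$ be the primitive of $A_0$ which equals
$a_n(m_0)T_{-m_0}$ over the line $X=m_0$. Between $X=m_i$ and $X=m_{i+1}$,
the map $\Phi$ is multiplied on the right by $T_{m_i}f(\xi_i,\eta_i)T_{-m_i}$.
By~\eqref{e:solve},
\begin{equation}\label{e:match}
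\Phi=a_n(m_i)T_{-m_i}\quad\text{over the line }X=m_i,\quad\text{for all }i.
\end{equation}
It follows that $\Phi(T_np)=\sigma\Phi(p)T_{-n}$. Indeed, both sides are
primitives of $\Ad(T_n)A_0$, and they agree over $X=m_0$.

\smallskip
\emph{Step 4: exact matching.} For $p\in E'$, write $x=x(p)$ and put
\[
u(p)=T_{-x}\Phi(p)^{-1}a_n(x).
\]
This map is $T_n$--invariant. Let $R$ be the compact set
$E'\cap\{0\leq X\leq40\}$; its translates by the $T_{m_i}$ cover $E'$. For
$p\in R$ put
\[
\Phi_i(p)=a_n(m_i)^{-1}\Phi(T_{m_i}p)\,T_{m_i}.
\]
By~\eqref{e:match}, $\Phi_i=1$ over $X=0$. Its logarithmic derivative is a
sum of boundedly many terms which tend to zero. So $\Phi_i\to1$ in $C^1(R)$
as $n\to\infty$, uniformly in $i$. Since
\[
u(T_{m_i}p)=T_{-x}\Phi_i(p)^{-1}a_n(m_i)^{-1}a_n(m_i+x),
\]
Lemma~\ref{l:tube}(b) shows that $u\circ T_{m_i}\to1$ in the same sense. In
particular, $\log u$ is defined for large $n$.

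Let $\psi(Y)$ be a smooth function which is $0$ for $Y\leq3/2$ and $1$ for
$Y\geq2$. Set
\[
\Phi'(p)=\Phi(p)\,T_x\exp\bigl(\psi(Y)\log u(p)\bigr)T_{-x}.
\]
Then $\Phi'=\Phi$ for $Y\leq3/2$, and $\Phi'=a_n(x)T_{-x}$ for $Y\geq2$.
Also $\Phi'(T_np)=\sigma\Phi'(p)T_{-n}$. The maps
$p\mapsto a_n(m_i)^{-1}\Phi'(T_{m_i}p)T_{m_i}$ tend to $1$ in $C^1(R)$,
uniformly in $i$. Hence $|\Phi'^{-1}d\Phi'|\leq1/2$ for large $n$.

Replace $A_0$ by $\Phi'^{-1}d\Phi'$ on $E'$, and extend this change
$\Delta$--equivariantly. This is possible because distinct translates of the
horoball $\{Y>1\}$ are disjoint. Doing the same at every cusp, we obtain a
form $A$ satisfying~\eqref{e:A}.

\smallskip
\emph{Step 5: gluing.} On $\{2<Y<3\}$ the chart $p\mapsto\Phi'(p)p$ is
exactly $\Psi_n$. By Lemma~\ref{l:tube}(a), it identifies this collar in
$E_0/\Delta$ with an open subset of $U_j$, preserving $G$--structures.
Truncate $E_0/\Delta$ at $Y=5/2$ in every cusp, and glue it to $V_0$ by the
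maps $\Psi_n$. The result is a compact manifold with a $G$--structure.

The attached piece is a disk bundle over $\Sigma=\Sigma_{g,b}$. The framing
of $K$ corresponds to the $T_s$--invariant trivialization over $\del\Sigma$.
In the real case this trivialization extends over $\Sigma$, so $e=0$. In the
complex case the bundle is $iT\Sigma$, trivialized by $i\del_X$. The complex
orientation is opposite to the orientation of $T\Sigma\oplus iT\Sigma$, so
$e=-\chi(\Sigma)=2g-2+b$.

Finally, in the complex case, the new complex structure is the pull--back of
the old one by $1+\hat A$. The planes $T\Sigma$ and $iT\Sigma$ are orthogonal
and $|A|<1/\sqrt2$, so $\Sigma$ is still totally real. An orientation of
$\Sigma$ therefore trivializes the determinant bundle over $\Sigma$. For
large $n$, the closure of $\Psi_n(P\cap\{Y\leq5/2\})$ is a totally real
annulus in $V$. It joins a circle of $\del\Sigma$ to $K_j$ and is transverse
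to $\del V$. Along it, our trivialization is homotopic to the one given by
the tangent and inward vectors of $K_j$. So the Chern number is zero.
\end{proof}

\medskip
\noindent\textbf{Part (a) of Theorem~\ref{t:main}.} An oriented
$1$--handlebody is the Kleinian manifold of a Schottky group. Choose disjoint
neighborhoods of $K_1,\dots,K_r$. Apply Proposition~\ref{p:handle}, with
$b=1$, to each knot in turn. No step changes the neighborhoods of the
remaining knots, so $g_i>N(K_i)$ suffices for all $i$. Now apply
Lemma~\ref{l:complete}.\qed

\medskip
\noindent\textbf{Part (b) of Theorem~\ref{t:main}.} The complex handles of
Proposition~\ref{p:handle} have large positive Euler number. We compensate
with pieces built on complex geodesics, whose normal bundles are negative.
We refer to~\cite{Ge} for the standard facts on Legendrian knots used below.

\begin{lem}\label{l:fuchsian}
For $h\geq1$ there are complex Kleinian manifolds $F_h$ and oriented
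Legendrian knots $L_h\subset\del F_h$ such that:
\begin{enumerate}
\item[(a)] $F_h\cong\Sigma_{h,1}\x D^2$, and $L_h$ is isotopic to
$\del\Sigma_{h,1}\x\{0\}$;
\item[(b)] the knots $L_h$ have neighborhoods which are all isomorphic, as
pairs with $G$--structure;
\item[(c)] $\tb(L_h)+h$ and $\rot(L_h)+3h$ do not depend on $h$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $SU(1,1)$ act on $\B\subset\C^2$ by
\[
(z_1,z_2)\longmapsto\Bigl(\frac{az_1+b}{\bar bz_1+\bar a},\
\frac{z_2}{\bar bz_1+\bar a}\Bigr).
\]
Take a Fuchsian group uniformizing a surface of genus $h$ with one funnel,
bounded by a geodesic of length $1$. The group is free, so it lifts to
$SU(1,1)$. Let $F_h$ be the Kleinian manifold of a lift. The disk $\{z_2=0\}$
gives a complex curve $S_h\cong\Sigma_{h,1}$ in $F_h$. Its normal bundle
$\nu$ satisfies $\nu^{\otimes2}=TS_h$. The manifold $F_h$ is the region
$\{|v|^2\leq\rho\}$ in $\nu$, where $\rho$ is a defining function of
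$\del S_h$. Hence it is $S_h\x D^2$ with rounded corners.

The square root $\nu$ is a spin structure on $S_h$. Since $\del S_h$ is
connected, it restricts to the bounding spin structure there. This determines
the lift of the boundary holonomy to $SU(1,1)$. So the parts of the $F_h$
lying over the funnels are all isomorphic. Let $L_h$ be one fixed Legendrian
approximation of $\del S_h$ in this part. This gives (a) and (b).

The numbers $\tb(L_h)$ and $\rot(L_h)$ are the degrees of $\nu$ and of
$TS_h\otimes\nu$, relative to boundary trivializations which do not depend on
$h$. Raising $h$ by one lowers the relative degree of $TS_h$ by $2$, and
hence that of $\nu$ by $1$. This gives (c).
\end{proof}

\begin{prop}\label{p:anyframing}
There is a constant $C_0$ with the following property. In the complex case,
let $K=K_1\cup\dots\cup K_b\subset\del V$ be admissible, with $b\geq0$. Let
$e,c$ be integers with $e+c\equiv b\pmod2$, and let
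\[
g\geq4\sum N(K_j)+|e|+|c|+C_0.
\]
Then $V(K,g,e)$ has a $G$--structure which agrees with the given one outside
the $U_j$, and for which the handle has Chern number $c$.
\end{prop}

\begin{proof}
Let $h_+,h_-\geq1$. Let $L_+\subset\del F_{h_+}$ be $L_{h_+}$ with $p$
positive and $q$ negative stabilizations, where $p,q\in\{0,1,2\}$. Let
$L_-=L_{h_-}\subset\del F_{h_-}$. By Lemma~\ref{l:fuchsian}(b), $N(L_+)$ and
$N(L_-)$ are bounded by an absolute constant $N'$, for either orientation.

Apply Proposition~\ref{p:handle} to the link $K\cup L_+\cup L_-$ in
$V\sqcup F_{h_+}\sqcup F_{h_-}$, with genus $g'>\sum N(K_j)+2N'$. By
Lemma~\ref{l:fuchsian}(a), the new handle together with $F_{h_+}$ and
$F_{h_-}$ is a disk bundle over $\Sigma_{g,b}$, attached to $V$ along $K$.
Orient $L_\pm$ so that $\Sigma_{g,b}$ induces the complex orientation on
$S_{h_+}$ and the opposite one on $S_{h_-}$.

Put $h=h_++h_-$ and $d=h_--h_+$. Adding the contributions of the three
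pieces, we find that the genus, Euler number and Chern number of this bundle
are
\[
g=g'+h,\qquad e=2g'+b-h+t,\qquad c=3d+s.
\]
Here $t=t_0-p-q$ and $s=s_0+p-q$, for absolute constants $t_0$ and $s_0$.
Since $\tb+\rot$ is odd for each of $L_+$ and $L_-$, the sum $t+s$ is even.

Conversely, given $g$, $e$ and $c$, we must take
\[
h=\frac{2g+b+t-e}{3},\qquad d=\frac{c-s}{3},\qquad g'=\frac{g+e-b-t}{3}.
\]
As $p$ and $q$ vary, $(t,s)$ takes every value modulo $3$. So we can make $h$
and $d$ integers, and then $g'=g-h$ is one too. Moreover
$h+d\equiv b+e+c\equiv0\pmod2$, so $h_\pm=(h\mp d)/2$ are integers. If $C_0$
is large enough, the hypothesis on $g$ gives $h_\pm\geq1$ and
$g'>\sum N(K_j)+2N'$.
\end{proof}

We can now prove part (b). Realize the $1$--handlebody $V$ as the Kleinian
manifold of a Schottky group in $PU(2,1)$. Isotope the attaching link to be
Legendrian. The $i$--th handle of $W(\g)$ has a certain Euler number $e_i$
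relative to the contact framing, and $e_i$ does not depend on $\g$. Fix
integers $c_i\equiv e_i+1\pmod2$. By Proposition~\ref{p:anyframing}, applied
to each knot in turn, and Lemma~\ref{l:complete}, $W(\g)$ is complex Kleinian
with Chern numbers $c_i$ whenever all the $g_i$ are large.

Fix a trivialization of $\det TV$. Then $c_1(W(\g))$ is the image of
\[
(\rho_1+c_1,\dots,\rho_r+c_r)\in\Z^r=H^2(W,V;\Z),
\]
where $\rho_i$ is the rotation number of $K_i$ in this trivialization. As the
$c_i$ vary, these vectors fill a coset of $2\Z^r$, and their images reduce to
$w_2$. The map $H^2(W,V;\Z)\to H^2(W;\Z)$ is onto, and two integral lifts of
$w_2$ differ by twice a class. So the $c_i$ can be chosen, independently of
$\g$, to give the prescribed class $c$.

It remains to show that the interior is Stein. The boundary is strictly
pseudoconvex. By Grauert's results~\cite{Gr}, the interior is Stein unless it
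contains an irreducible compact curve $Z$, and any such curve has
$Z\cdot Z<0$. Let $(n_1,\dots,n_r)\neq0$ be the class of $Z$ in
$H_2(W(\g),V;\Z)=\Z^r$. Choose $i$ with $\mu=|n_i|$ maximal.

Project the $i$--th handle to its core, and collapse everything else to a
point. This maps the normalization $\widetilde Z$ with degree $n_i$ to the
closed surface of genus $g_i$. Kneser's inequality and the adjunction formula
give
\[
\mu(2g_i-2)\leq 2g(\widetilde Z)-2\leq Z\cdot Z-\langle c,Z\rangle
\leq\mu\sum_k|\rho_k+c_k|.
\]
This is impossible when $g_0$ is large.\qed

\medskip
\noindent\textbf{Theorem~\ref{t:plumbing}.} Let $V$ be a disjoint union of
copies of $\B\subset\C^2$, one for each edge of the graph. In the boundary of
each, place a copy of one fixed Legendrian Hopf link, with fixed disjoint
neighborhoods of its two components. Orient it according to the sign of the
edge. The plumbing is obtained by attaching, for each vertex $v$, a disk
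bundle over $\Sigma_{g_v,b_v}$ along $b_v$ of these circles.

The Euler number of this bundle is $e_v$ relative to the Seifert framings.
Relative to the contact framings it differs from $e_v$ by at most a constant
times $b_v$. Only finitely many pairs $(U,K)$ occur, so the numbers $N(K)$
are bounded by an absolute constant. Apply Proposition~\ref{p:anyframing} to
each vertex in turn, with Chern number $0$ or $1$ according to parity. Its
hypothesis holds when $g_v\geq C(b_v+|e_v|+1)$, for a suitable absolute
constant $C$. Lemma~\ref{l:complete} completes the proof.\qed

\end{document}
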